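# An Ornstein isomorphism theorem for quantum lattice systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider state-preserving $\mathbb Z^d$-actions on von Neumann algebras generated by a local net of finite-dimensional, modular-invariant subalgebras. Such an action is conjugate to a noncommutative Bernoulli shift if and only if it satisfies a very weak Bernoulli condition. The Bernoulli actions are classified by entropy and modular point spectrum. This classifies the shifts of faithful product states on spin lattices, including type III, and the observable noncommutative Markov chains on matrix algebras. It also shows that the canonical shift of a finite depth subfactor is Bernoulli and is determined up to conjugacy by the index.

## 1. Introduction

The scattering theory of Kümmerer and Maassen [KM], which Gohm [Go] recast as observability of a linear system, conjugates a noncommutative Markov chain to the Bernoulli shift that drives it. Behind it lie the two questions that Ornstein theory [Or, FO] answers in the commutative case. Which systems are Bernoulli? When are two Bernoulli systems conjugate?

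**Previous results.** Connes and Størmer [CS] introduced Bernoulli shifts of the hyperfinite II$_1$ factor and distinguished them by entropy. Pimsner and Popa [PP] identified the shift on the Jones projections with one of these when the index exceeds 4. For smaller index, and for canonical shifts of finite depth subfactors, the entropy is known [PP, Ch]. Golodets and Neshveyev [GN] constructed non-Bernoulli quantum K-systems.

The strongest classification I know is the recent theorem [CSB] that Connes–Størmer shifts of equal entropy are conjugate. It gives a conjugacy of the underlying classical Bernoulli shifts that matches their equal-product equivalence relations. It concerns one family of tracial $\mathbb Z$-actions, each with an invariant Cartan subalgebra.

Here both questions are answered for all local systems. No trace, product structure or Cartan subalgebra is assumed, and $d$ is arbitrary.

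### Definitions

Every algebra comes with a faithful normal state, written $\varphi$. *Subalgebras* are unital and invariant under the modular group. *Embeddings* are state-preserving isomorphisms onto such subalgebras, and conjugacies preserve states. Let $\Gamma(M)\subset\mathbb R_+^*$ be the group generated by the eigenvalues of the modular operator.

A finite-dimensional algebra is a sum $A=\bigoplus_z A_z$ over its minimal central projections. The *fibres* $A_z$ are full matrix algebras with normalized states $\varphi_z$. With $S$ the von Neumann entropy, put
$$q(A)=\sum_z\varphi(z)S(A_z).$$

A **local system** is a state-preserving action $\alpha$ of $\mathbb Z^d$ on $M\ne\mathbb C$ that admits a *net*. This is a family of finite-dimensional subalgebras $A_I$, indexed by the finite boxes $I\subset\mathbb Z^d$ and generating $M$, such that
$$A_I\subset A_J\ \ (I\subset J),\qquad [A_I,A_J]=0\ \ (I\cap J=\emptyset),\qquad \alpha^j(A_I)=A_{I+j}.$$
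Write $A_L=A_{[0,L)^d}$. The *entropy of the net* is $q=\lim L^{-d}q(A_L)$; the limit exists by Lemma 2.1.

The centres of the algebras $\alpha^{\ell j}(A_\ell)$ define a classical stationary process $Y^\ell=(Y^\ell_j)_{j\in\mathbb Z^d}$. Let $\mu$ be its law on $[0,m)^d$. These variables commute with each minimal central projection $z$ of $A_{m\ell}$, so they have a conditional law $\mu_z$. The net is **very weakly Bernoulli (VWB)** if, for every $\ell$,
$$\lim_{m\to\infty}\sum_z\varphi(z)\,\bar d(\mu_z,\mu)=0 .$$
Here $\bar d$ is the minimum, over couplings, of the expected proportion of differing coordinates.

Let $\rho\in M_n$, $n\geq2$, be a faithful density matrix, and let $G\subset U(n)$ be a compact group commuting with $\rho$. Let $\mathcal B(\rho,G)$ be the shift on the $G$-fixed points of $(M_n,\rho)^{\otimes\mathbb Z^d}$. Trivial $G$ gives the full shift, and $G=\overline{\{\rho^{it}\}}$ gives the Connes–Størmer shift. A system is **Bernoulli** if it is conjugate to a finite or countable tensor product of such shifts. The tensor products serve only to realize infinite entropy and infinitely generated $\Gamma$.

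### Results

**Theorem A.** *A local system is Bernoulli if and only if one of its nets is VWB. In that case all its nets are VWB and have the same entropy $h$.*

**Theorem B.** *Let $M,N$ be Bernoulli $\mathbb Z^d$-systems.*

1. *They are conjugate if and only if $h(M)=h(N)$ and $\Gamma(M)=\Gamma(N)$.*
2. *$M$ embeds equivariantly in $N$ if and only if $h(M)\le h(N)$ and $\Gamma(M)\subset\Gamma(N)$.*

*Every pair $(h,\Gamma)$ with $0<h\le\infty$ and $\Gamma$ countable occurs.*

**Corollary C.** *The shifts on $(M_n,\rho)^{\otimes\mathbb Z^d}$ and $(M_m,\sigma)^{\otimes\mathbb Z^d}$ are conjugate if and only if $S(\rho)=S(\sigma)$ and the eigenvalue ratios of $\rho$ and of $\sigma$ generate the same group.*

For example, the eigenvalue lists $\frac1{16}(8,4,1,1,1,1)$ and $\frac1{32}(16,8,4,1,1,1,1)$ give conjugate shifts. The list $\frac18(4,1,1,1,1)$ has the same entropy and gives a different one.

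Next let $X$ be an object of a unitary tensor category with simple unit. The algebras $A_{[a,b)}=\operatorname{End}(X^{\otimes(b-a)})$, with the normalized spherical trace, define a local $\mathbb Z$-system unless they are all trivial. Write $X^{\otimes L}=\bigoplus_U m_UU$ with $U$ simple. Let $H_L$ be the Shannon entropy of the distribution $p_L(U)=m_U\dim(U)/\dim(X)^L$.

**Corollary D.** *This system is Bernoulli if and only if $H_L=o(L)$. In particular:*

1. *The two-sided canonical shift of a finite depth subfactor of index $\lambda>1$ is conjugate to the Connes–Størmer shift of entropy $\log\lambda$.*
2. *The two-sided shift $e_i\mapsto e_{i+1}$ on the Jones projections of index $1<\lambda\le4$ is conjugate to the Connes–Størmer shift of entropy $\frac12\log\lambda$.*

Finally let $A$ and $C\neq\mathbb C$ be matrix algebras, and let $\gamma$ be an automorphism of $A\otimes C$ preserving the product state. The associated Markov chain is $T=\gamma\circ(\mathrm{id}\otimes\text{shift})$ on $A\otimes C^{\otimes\mathbb Z}$, with $\gamma$ acting at site $0$. Let $Q$ be the expectation onto $C^{\otimes\mathbb Z}$. The chain is *asymptotically complete* if $T^na-QT^na\to0$ in $L^2$ for all $a\in A$. This is equivalent to observability [Go, §5].

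**Corollary E.** *Such a chain is Bernoulli if and only if it is asymptotically complete. Two asymptotically complete chains are conjugate if and only if they have the same $S(C)$ and the same $\Gamma(C)$.*

To my knowledge Theorems A and B are new, apart from the Connes–Størmer case of B(1). The proof does not use [CSB], and it does not give the Cartan-preserving refinement obtained there.

**Method.** We use the Baire category approach of Burton and Rothstein (see [BKS]), with joinings represented by Markov maps as in [BCM]. There are two main constructions. First, a repeated interaction with a recycled ancilla makes a noisy block code almost multiplicative (§4). Second, a measure-and-reset procedure supplies independent markers, in the spirit of [KS], although the translates of the marker need not commute (§6).

## 2. Preliminaries

Write $\langle y,x\rangle=\varphi(y^*x)$ and $\|x\|=\langle x,x\rangle^{1/2}$. The operator norm is $\|x\|_\infty$. An *eigenoperator* with eigenvalue $\gamma$ satisfies $\sigma_t^\varphi(x)=\gamma^{it}x$, and then $\varphi(xy)=\gamma\varphi(yx)$ for all $y$. Left and right multiplication by it are bounded on $L^2$ in terms of $\gamma$ and $\|x\|_\infty$. On the centralizer, $\varphi$ is a trace.

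A *Markov map* is unital, completely positive and state-preserving, and it intertwines the modular groups. It is an $L^2$-contraction, and its $L^2$-adjoint is Markov [AC]. The adjoint of the inclusion of a subalgebra $A$ is the conditional expectation $E_A$. The Markov maps between two algebras with separable preduals form a compact metrizable space in the weak operator topology of $L^2$. Limits of maps refer to this topology.

Define the *defect*
$$D_\Phi(x)=(\|x\|^2-\|\Phi x\|^2)^{1/2}=\|(1-\Phi^*\Phi)^{1/2}x\|.$$
It is a seminorm, and
$$\|\Phi^*\Phi x-x\|\le D_\Phi(x)\le\|x\|,\qquad D_{\Psi\Phi}(x)^2=D_\Phi(x)^2+D_\Psi(\Phi x)^2. \tag{1}$$
We say $\Phi$ *has defect at most $\varepsilon$ on a subspace $V$* if $D_\Phi\le\varepsilon\|\cdot\|$ there. The same bound then holds for $\Phi\otimes\mathrm{id}_P$ on $V\otimes L^2(P)$. For unit vectors $x,y$,
$$\|\Phi^*y-x\|^2\le2\|\Phi x-y\|. \tag{2}$$

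For $f$ in the centralizer,
$$D_\Phi(xf)\le\|x\|_\infty D_\Phi(f)+\|f\|_\infty D_\Phi(x). \tag{3}$$
To see this, take a Stinespring dilation $\Phi(x)=V^*xV$, so that $D_\Phi(x)=\|(1-VV^*)xV1\|$. Insert $(1-VV^*)+VV^*$ between $x$ and $f$, and use that $\Phi(f)$ is in the centralizer.

If $D_\Phi=0$, then $\Phi(x^*x)=\Phi(x)^*\Phi(x)$ for all $x$, so $\Phi$ is an embedding.

**Lemma 2.1.** *Consider finite-dimensional subalgebras of $M$.*

1. *$E_{A'\cap M}(a)=\sum_z\varphi_z(a)z$ for $a\in A$.*
2. *The fibres of a join of commuting subalgebras are tensor products of their fibres, with the product states.*
3. *$q$ is additive over commuting joins and increasing under inclusion.*

*Proof.* For $c\in A'\cap M$, the functional $a\mapsto\varphi(ca)$ satisfies the KMS relation on $A$. On each fibre it is therefore a multiple of $\varphi_z$. This gives the first two statements and additivity.

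If $A\subset B$, then a fibre of $B$ has density $\bigoplus_zp_z\,\rho_z\otimes\rho'_z$, where $\rho_z$ is the density of $A_z$. Its entropy is at least $\sum_zp_zS(A_z)$. Average over the fibres of $B$. ∎

Thus $q(A_L)\ge\lfloor L/\ell\rfloor^dq(A_\ell)$, and the entropy of a net exists and equals $\sup_\ell \ell^{-d}q(A_\ell)$.

For $\ell\mid L$, the *$\ell$-blocks* of $[0,L)^d$ are the cubes $\ell j+[0,\ell)^d$ inside it. When $\ell$ is fixed, we write $x_j=\alpha^{\ell j}x$, and $\operatorname{Av}_j$ for the average over these blocks.

**Lemma 2.2.** *If the net is VWB, then $M$ is a factor, $q>0$, and each $Y^\ell$ is mixing. In particular $Y^\ell$ obeys the weak law of large numbers along any finite sets whose sizes tend to infinity.*

*Proof.* Let $x$ be central with $\varphi(x)=0$. After translating $x$, choose $\ell$ so that $x'=E_{A_\ell}x\in Z(A_\ell)$ is within $\varepsilon$ of $x$. The element $E_{A_L}x_j\in Z(A_L)$ is within $\varepsilon$ of $x'_j$, so $\|E_{Z(A_L)}x'_j\|\ge\|x\|-2\varepsilon$. By VWB the average of the left side tends to $0$ as $L\to\infty$. Hence $x=0$.

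Since $M\neq\mathbb C$, some $A_\ell$ is noncommutative, so $q>0$. For local $x$, weak limit points of $\alpha^jx$ as $j\to\infty$ are central, so they equal $\varphi(x)$. This is mixing, and the law of large numbers follows by computing variances. ∎

## 3. Tame maps

Fix a countable group $\Gamma\subset\mathbb R_+^*$. A *$\Gamma$-algebra* is an algebra $P$ with $\Gamma(P)\subset\Gamma$ that is generated by an increasing sequence of finite-dimensional subalgebras. All algebras in §§3–7 are $\Gamma$-algebras.

The **tame** maps form the smallest class of Markov maps between $\Gamma$-algebras that contains all embeddings and their adjoints and is closed under composition and limits. They are a variant of the factorizable maps studied in [HM].

Checking on generators shows that tame maps are closed under adjoints, tensor products and weighted direct sums. The *trivial map* $x\mapsto\varphi(x)1$ is tame.

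**Mixing rule.** Let $P=\bigoplus P_i$ and $Q=\bigoplus Q_j$ be finite sums, let $(w_{ij})$ be a coupling of their weights, and let $\Phi_{ij}:P_i\to Q_j$ be tame. Then
$$(\Phi x)_j=\sum_iw_{ij}\Phi_{ij}(x_i)\Big/\sum_iw_{ij}$$
is tame. Indeed it factors as $P\to\bigoplus_{ij}P_i\to\bigoplus_{ij}Q_j\to Q$. In particular, convex combinations of tame maps are tame.

The next lemma says that tame maps between matrix algebras are limits of thermal operations, in the terminology of [BHORS].

**Lemma 3.1.** *Let $\Phi:C\to B$ be a tame map of matrix algebras with $\Gamma(C)\subset\Gamma(B)$. Then $\Phi$ is a limit of maps $(\mathrm{id}\otimes\varphi)\circ i$, where $i:C\to B\otimes E$ is an embedding and $E$ is a matrix algebra with $\Gamma(E)\subset\Gamma(B)$.*

*Proof.* Let $R$ be an infinite tensor product in which each of the countably many matrix $\Gamma$-algebras occurs infinitely often. Let $R_0$ be its centralizer. Exchanges of equal tensor factors are implemented by unitaries in $R_0$. The Hewitt–Savage argument then gives $R_0'\cap R=\mathbb C$, so $R_0$ is a II$_1$ factor.

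For each $\gamma\in\Gamma$ there is a nonzero partial isometry in $R$ with eigenvalue $\gamma$. Cut it down and move it using $R_0$. By exhaustion, any projections $e,f\in R_0$ with $\varphi(f)=\gamma\varphi(e)$ are the initial and final projections of such a partial isometry.

Using matrix units, it follows that every finite-dimensional $\Gamma$-algebra embeds in $R$, uniquely up to a unitary of $R_0$. Extending embeddings step by step, every $\Gamma$-algebra embeds in $R$.

Let $\mathcal T$ be the closed convex hull of $\{\operatorname{Ad}u:u\in U(R_0)\}$. It is closed under products and adjoints. We show that it contains $E_F$ for every finite-dimensional subalgebra $F\subset R$.

Suppose $x$ commutes with $F'\cap R_0$. Then it commutes with $Z(F)$. Take matrix units $e_{ab}$ of a fibre of $F$ that are eigenoperators, and put $e=e_{11}$. For $y\in eR_0e$ we have $\sum_ce_{c1}ye_{1c}\in F'\cap R_0$. Hence
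$$e_{1a}xe_{b1}\in(eR_0e)'\cap eRe=(R_0'\cap R)e=\mathbb Ce.$$
So $(F'\cap R_0)'\cap R=F$. The mean ergodic theorem for the group $\operatorname{Ad}U(F'\cap R_0)$ gives $E_F\in\mathcal T$.

We claim that $\iota_Q\Phi\iota_P^*\in\mathcal T$ for every tame $\Phi:P\to Q$ and all embeddings $\iota_P,\iota_Q$ into $R$. If $\Phi$ is an embedding and $P_n\uparrow P$ are finite-dimensional, this map is the limit of
$$\iota_Q\Phi E_{P_n}\iota_P^*=\operatorname{Ad}u_n\circ E_{\iota_P(P_n)},\qquad u_n\in U(R_0).$$
The property passes to adjoints and limits. It passes to compositions because $\iota^*\iota=\mathrm{id}$. This proves the claim.

Now take $B$ and $C$ to be distinct tensor factors of $R$. By the claim and Kaplansky's density theorem, $\Phi$ is approximated by maps
$$c\mapsto k^{-1}\sum_{s=1}^kE_B(u_scu_s^*),$$
where the $u_s$ are unitaries in the centralizer of a finite subproduct $B\otimes E_0\supset C$. Put $E=E_0\otimes(M_k,\mathrm{tr})$ and $i(c)=\sum_su_scu_s^*\otimes e_{ss}$.

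This proves the lemma with $\Gamma(E)\subset\Gamma$. Let $E'\subset E$ be the span of the eigenoperators with eigenvalues in $\Gamma(B)$. Since $\Gamma(C)\subset\Gamma(B)$, we have $i(C)\subset B\otimes E'$. So $\Phi$ is tame relative to the group $\Gamma(B)$. Repeat the argument with that group. ∎

## 4. Two coding lemmas

**Lemma 4.1.** *Let $E,K$ be matrix algebras with $S(E)<S(K)$ and $\Gamma(E)\subset\Gamma(K)$, and let $\varepsilon>0$. For all large $n$ there is a tame map $E^{\otimes n}\to K^{\otimes n}$ with defect at most $\varepsilon$ on each tensor factor.*

*Proof.* Let $\mu(t)$ be $t$ times the multiplicity of the eigenvalue $t$ in the density of $E^{\otimes n}$. Define $\nu$ in the same way for $K^{\otimes n}$. These probability measures on $\mathbb R_+^*$ are $n$-fold convolution powers and have polynomially many atoms.

Both are asymptotically invariant in total variation under $\Gamma(E)$. For a ratio of two one-site eigenvalues, condition on everything except the choices between those two. What remains is a binomial law with a growing number of trials. The elements under which a sequence of measures is asymptotically invariant form a group, which gives the assertion.

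Fix a box $F$ in the free abelian group $\Gamma(E)$, and partition $\mathbb R_+^*$ into translates $tF$. Below, $t$ and $s$ index these translates. Put
$$Z=\sum_t\max_{g\in F}\mu(tg),\qquad\nu_-(s)=\min_{g\in F}\nu(sg).$$
Then $\sum_s\nu_-(s)\le|F|^{-1}\le Z$, and both outer terms tend to $|F|^{-1}$.

Let $\mathcal H_t$ be the sum of the source eigenspaces with eigenvalues in $tF$. Let $P=\bigoplus_tB(\mathcal H_t)\subset E^{\otimes n}$, and put
$$m(t,s)=\Big\lfloor\frac{t\,\nu_-(s)}{sZ}\Big\rfloor .$$
For $g\in F$,
$$\sum_tm(t,s)\frac{\mu(tg)}{tg}\le\frac{\nu(sg)}{sg}.$$
So the target Hilbert space contains, for all $t$ and $s$ at once, $m(t,s)$ mutually orthogonal copies of $\mathcal H_t$ in which eigenvalue $tg$ goes to eigenvalue $sg$.

This defines a homomorphism $\theta:P\to K^{\otimes n}$, possibly nonunital, that intertwines the modular groups. On $B(\mathcal H_t)$ it multiplies the state by
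$$c_t=\sum_sm(t,s)s/t\le1 .$$
Rounding costs at most $s/t$ in each term. Fix $0<\delta<(S(K)-S(E))/2$. Outside sets of mass $o(1)$ we have $t\ge e^{-n(S(E)+\delta)}$ and $s\le e^{-n(S(K)-\delta)}$. Only polynomially many $s$ occur, so $c_t\to1$ uniformly over these $t$. Hence $f=1-\theta(1)$ satisfies $\varphi(f)\to0$.

Define
$$\Theta(y)=\theta(y)+\frac{\varphi(y)-\varphi(\theta y)}{\varphi(f)}\,f,$$
omitting the last term if $f=0$. The mixing rule, applied to $P\to\theta(P)\oplus\mathbb Cf$, shows that $\Theta$ is tame. Also $D_\Theta(y)^2\le\|y\|_\infty^2\varphi(f)$.

If $x$ is an eigenoperator with eigenvalue $\gamma$ in one tensor factor, then
$$D_{E_P}(x)^2=\|x-E_Px\|^2\le\|x\|_\infty^2\,Z\,\#\{g\in F:\gamma g\notin F\}.$$
Choose $F$ large and then $n$ large. The map $\Theta E_P$ has the required property. ∎

For a map between tensor products, its *compression* to a source factor and a target factor is its restriction to the first, followed by the expectation onto the second.

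**Lemma 4.2.** *Let $\Phi:C\to B$ be a tame map of matrix algebras with $S(C)<S(B)$ and $\Gamma(C)\subset\Gamma(B)$, and let $\varepsilon>0$. There are integers $1\le n\le n'\le(1+\varepsilon)n$ and a tame map $C^{\otimes n}\to B^{\otimes n'}$ such that, for every $j\le n$:*

- *its defect on the $j$-th factor is at most $\varepsilon$;*
- *its compression to the $j$-th factors is within $\varepsilon$ of $\Phi$.*

The reuse of an ancilla below resembles catalysis in quantum information [Wi].

*Proof.* By Lemma 3.1 choose $i:C\to B\otimes E$ such that $\Phi'=(\mathrm{id}\otimes\varphi)i$ is within $\varepsilon$ of $\Phi$. Replace $E$ by $E\otimes E$, leaving the second copy unused. Let $K$ be the relative commutant of $i(C)$. By Lemma 2.1, $i$ extends to a state-preserving isomorphism
$$U:K\otimes C\to B\otimes E.$$
Here $S(K)>S(E)$, and $\Gamma(E)\subset\Gamma(K)$ because of the unused copy.

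We claim that for all $k\geq1$ and $\eta>0$ there are $m$ and a tame map
$$\Psi_k:C^{\otimes km}\to B^{\otimes km}\otimes E^{\otimes m}$$
with defect at most $\eta$ on each factor, and with every compression $C_j\to B_j$ equal to $\Phi'$.

For $k=1$ take $i$. For the inductive step take $\Psi_k$ with defect at most $\eta/2$. Lemma 4.1 gives $b$ and a tame map
$$\Theta:(E^{\otimes m})^{\otimes b}\to(K^{\otimes m})^{\otimes b}$$
with defect at most $\eta/2$ on each copy of $E^{\otimes m}$. Apply $\Psi_k^{\otimes b}$, and then apply $\Theta$ to the ancillas. Pair the resulting $mb$ copies of $K$ with $mb$ new source factors $C$, and apply $U^{\otimes mb}$. This defines $\Psi_{k+1}$, with $mb$ in place of $m$.

The image under $\Psi_k^{\otimes b}$ of an old source factor involves only one copy of $E^{\otimes m}$. So its total defect is at most $\eta$, by (1). Its compression is unchanged, because the later maps do not act on the old factors $B$. On a new source factor, $\Psi_{k+1}$ is a copy of $i$. This proves the claim.

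Choose $s$ with $sS(B)>S(E)$, and then $k\ge s/\varepsilon$. Take $\Psi_k^{\otimes b}$ with $\eta=\varepsilon/2$. Follow it by a map $(E^{\otimes m})^{\otimes b}\to(B^{\otimes sm})^{\otimes b}$ from Lemma 4.1 with defect at most $\varepsilon/2$. ∎

## 5. Block codes

A map $\Psi:\mathcal A\to\mathcal B$ of finite-dimensional algebras is **fibrewise** if there are tame maps $\Psi_{z,w}:\mathcal A_z\to\mathcal B_w$ with
$$(\Psi x)_w=\sum_z\varphi(z)\Psi_{z,w}(zx).$$
It is tame by the mixing rule.

Suppose we have fibrewise maps $\mathcal A^i\to\mathcal B^i$, where the $\mathcal A^i$ commute in one algebra and the $\mathcal B^i$ commute in another. By Lemma 2.1, tensoring the maps on fibres gives a fibrewise **product map** $\bigvee\mathcal A^i\to\bigvee\mathcal B^i$. It extends the product map of every subfamily. The centres need not be independent.

**Lemma 5.1.** *Let the net be VWB, and fix $\ell$ and $\varepsilon>0$. For all large multiples $L$ of $\ell$ there are maps as follows, with the estimates holding for all unit vectors $x\in A_\ell$.*

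1. *Tame maps $\sigma_z$ from the join $\mathcal A$ of the $\ell$-block algebras to the fibres $(A_L)_z$, such that $\sigma=(\sigma_z)_z:\mathcal A\to A_L$ satisfies $\operatorname{Av}_j\|\sigma^*x_j-x_j\|\le\varepsilon$.*
2. *A fibrewise map $\kappa:A_L\to C$ to a matrix algebra with $S(C)\le(1+\varepsilon)q(A_L)$, such that $\operatorname{Av}_jD_\kappa(x_j)\le\varepsilon$.*

*Proof.* Put $\delta_z=\bar d(\mu,\mu_z)$ and $\delta=\sum_z\varphi(z)\delta_z$, so $\delta\to0$. The algebras $\mathcal A$ and $z\mathcal A$ are sums of the fibres $\bigotimes_j(A_\ell)_{u_j}$, with weights $\mu(u)$ and $\mu_z(u)$ respectively.

Take an optimal coupling $(u,v)$ of these weights. On the $j$-th factor use the identity if $u_j=v_j$, and the trivial map otherwise. The mixing rule gives a tame map $\sigma_z:\mathcal A\to z\mathcal A\subset(A_L)_z$. In the norm of $\varphi_z$,
$$\operatorname{Av}_j\|\sigma_zx_j-zx_j\|_z^2\le4\|x\|_\infty^2\delta_z,\qquad \operatorname{Av}_j\big|\|zx_j\|_z^2-1\big|\le\|x\|_\infty^2\delta_z. \tag{4}$$
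Averaging over $z$ and using (2) proves the first statement.

The fibres with $\delta_z\le\sqrt\delta$ have total weight at least $1-\sqrt\delta$. One of them, $C=(A_L)_{z_0}$, therefore has $S(C)\le q(A_L)/(1-\sqrt\delta)$. The map $\kappa=\sigma_{z_0}\sigma^*$ is fibrewise, with components $\sigma_{z_0}\sigma_z^*$. By (4) and the first statement, $\operatorname{Av}_j\|\kappa x_j\|\to1$. ∎

For the rest of §§5–7, $(M,\alpha)$ and $(N,\beta)$ have VWB nets $(A_I)$ and $(B_I)$. Their entropies satisfy $q_M\le q_N$, and $\Gamma(M)\subset\Gamma:=\Gamma(N)$.

**Proposition 5.2.** *Let $\Phi:M\to N$ be tame and equivariant, and fix $\ell$ and $\varepsilon>0$. There are a multiple $L$ of $\ell$, a subalgebra $\mathcal A\subset A_L$ containing all $\ell$-block algebras, a subalgebra $\mathcal B\subset B_L$, and a fibrewise map $\Psi:\mathcal A\to\mathcal B$ such that, for all unit vectors $x\in A_\ell$ and $y\in B_\ell$,*
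$$\operatorname{Av}_jD_\Psi(x_j)\le\varepsilon,\qquad\operatorname{Av}_j|\langle y_j,\Psi x_j\rangle-\langle y,\Phi x\rangle|\le\varepsilon .$$

*Proof.* Fix a small $\delta>0$. Take $\kappa_0:A_{L_0}\to C_0$ from Lemma 5.1(2), with error $\delta$. Let $L_1$ be a large multiple of $L_0$, and let $\mathcal A_1\subset A_{L_1}$ be the join of the $L_0$-block algebras.

Use $\kappa_0$ on a proportion between $1-3\delta$ and $1-2\delta$ of these blocks, and the trivial map on the others. The product is a fibrewise map $\kappa:\mathcal A_1\to C$, where $C$ is a tensor power of $C_0$. It satisfies $\operatorname{Av}_jD_\kappa(x_j)\le4\delta$. For large $L_1$,
$$S(C)\le(1-\delta)(L_1/L_0)^dq(A_{L_0})<q(B_{L_1}),\qquad\Gamma(C)=\Gamma(C_0)\subset\Gamma(B_{L_1}). \tag{5}$$
The strict inequality uses $L_0^{-d}q(A_{L_0})\le q_N$ and $q_N>0$. The inclusion uses that $\Gamma(C_0)$ is finitely generated.

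Enlarge $L_1$ if necessary, and take the maps $\sigma_w$ of Lemma 5.1(1) for $B_{L_1}$, with error $\delta$. Let $E$ be the expectation onto their domain, and put
$$\Phi_w=\sigma_wE\Phi\kappa^*:C\to(B_{L_1})_w,\qquad\hat\Phi=(\Phi_w)_w:C\to B_{L_1}.$$
Since $\langle y_j,\hat\Phi\kappa x_j\rangle=\langle\sigma^*y_j,\Phi\kappa^*\kappa x_j\rangle$, equivariance and (1) give
$$\operatorname{Av}_j|\langle y_j,\hat\Phi\kappa x_j\rangle-\langle y,\Phi x\rangle|\le5\delta. \tag{6}$$

Now fix a small $\eta>0$. Choose positive integers $n_w$, with sum $n$, whose proportions are so close to $\varphi(w)$ that
$$n_w/n\le(1+\eta)\varphi(w),\qquad \sum_wn_wS((B_{L_1})_w)>nS(C).$$
This is possible by (5), and Lemma 4.2 applies to $\bigotimes_w\Phi_w^{\otimes n_w}$. Apply it with error $\eta$, and add source factors that are mapped trivially. We obtain a tame *code*
$$C^{\otimes k}\to\bigotimes_{i=1}^k(B_{L_1})_{w_i}$$
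for a list $(w_i)$ with frequencies $n_w/n$. All but a proportion $\eta$ of the positions $i$ are *good*: the defect there is at most $\eta$, and the compression is within $\eta$ of $\Phi_{w_i}$.

Let $L$ be a large multiple of $L_1$, and let $\mathcal B\subset B_L$ be the join of the $L_1$-block algebras. A fibre of $\mathcal B$ is given by an array $(w_i)$. Sort as many of its positions as possible into copies of the list. Use the code on each copy and the trivial map on the remainder. By Lemma 2.2, for large $L$ the expected proportion of positions that are not good is at most $3\eta$.

This defines a fibrewise map $\Psi':C^{\otimes(L/L_1)^d}\to\mathcal B$. For $c\in C$ and $b\in B_{L_1}$, let $c_i$ and $b_i$ be their copies at position $i$. Averaging over fibres gives
$$\operatorname{Av}_iD_{\Psi'}(c_i)^2\le4\eta\|c\|^2,\qquad\operatorname{Av}_i|\langle b_i,\Psi'c_i\rangle-\langle b,\hat\Phi c\rangle|\le7\eta\|b\|_\infty\|c\|.$$

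Let $\mathcal A\subset A_L$ be the join of the translates of $\mathcal A_1$ to the $L_1$-blocks. Let $\Psi$ be the product of the translates of $\kappa$, followed by $\Psi'$. By (1) and (6), it has the required properties when $\delta$ and $\eta$ are small. ∎

## 6. Markers

To make a block code equivariant, we must read the positions of the blocks from $N$ while hardly disturbing $N$. Let $\Omega_\pi=\{0,1\}^{\mathbb Z^d}$, with independent coordinates $\omega_j$ of mean $\pi$.

**Proposition 6.1.** *Let $F\subset N$ be a finite set of local elements, and let $\eta>0$. There are $\pi\in(0,\eta)$ and a tame equivariant map $\Lambda:N\otimes L^\infty(\Omega_\pi)\to N$ with*
$$\|\Lambda(y\otimes1)-y\|\le\eta\quad(y\in F),\qquad D_\Lambda(1\otimes\omega_0)^2\le\eta\pi .$$

*Proof.* **Step 1: words with small self-overlap.** Fix $0<\delta<\min(\eta,1)/3$. Some $B_\ell$ is noncommutative. By Lemma 2.2, a large cube contains an $\ell$-block with a noncommutative fibre with probability near $1$. So we can fix $r$ such that the noncommutative fibres of $B_r$ have total weight at least $1-\delta$.

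Choose minimal projections of $B_r$ that lie in the centralizer and sum to $1$. Call them *letters*. A letter is *free* if its fibre is noncommutative. The conditional probability of a free letter in its fibre is at most some $\lambda<1$.

Let $K\to\infty$, and put
$$\Sigma=\{(3r\cdot2^i,0,\dots,0):1\le i\le K\},\qquad\mathcal D=\bigvee_{s\in\Sigma}\beta^s(B_r),\qquad\pi=K^{-6}.$$
A *word* is a projection $w=\prod_{s\in\Sigma}\beta^s(e_s)$, where the $e_s$ are letters. It is *good* if at least $K/2$ of its letters are free. This depends only on its fibre in $\mathcal D$. By Markov's inequality the good fibres have weight at least $1-2\delta$.

Let $J$ be the set of $j\ne0$ for which $\Sigma+[0,r)^d$ meets its translate by $j$. Then $|J|=O(K^2)$. Put $t_j=\sum_{w\text{ good}}\varphi(w\,\beta^jw)$. We claim that
$$\sum_{j\in J}\sqrt{t_j}\to0. \tag{7}$$

Suppose $|j|_\infty\ge r$. The nonzero differences of $\Sigma$ are distinct elements of $3r\mathbb Z^d$. So at most one of the $K$ translated cubes meets an original cube. Drop the corresponding letter of $\beta^jw$ and use Lemma 2.1(2). This gives $\varphi(w\,\beta^jw)\le\lambda^{K/2-1}\varphi(w)$ for good $w$, so $t_j\le\lambda^{K/2-1}$.

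There remain the finitely many $j$ with $0<|j|_\infty<r$. On a fibre $z$ of $B_{[-r,2r)^d}$, put
$$g(z)=\sum_{e\text{ letter}}\varphi_z(e\,\beta^je)=1-\tfrac12\sum_e\|e-\beta^je\|_z^2\in[0,1].$$
A local element fixed by $\beta^j$ is central in $N$, hence scalar. So $g<1$ on some fibre. The cubes $s+[-r,2r)^d$, $s\in\Sigma$, are disjoint. If $z_s$ are their random fibres, Lemma 2.1(2) gives $t_j\le\mathbb E\prod_sg(z_s)$. This tends to $0$ by Lemma 2.2, which proves (7).

**Step 2: the marker.** Let $p$ be the sum of a random set of good words, each included independently with probability $\pi$. Then
$$\mathbb E\,\varphi(p)\le\pi,\qquad \mathbb E\,\varphi(p\,\beta^jp)\le\pi^2+\pi t_j.$$
On a good fibre $z$ of $\mathcal D$, the number $\pi_z=\varphi_z(p)$ has mean $\pi$ and variance at most $\pi\lambda^{K/2}$.

Define $a\in\mathcal D$ on every fibre by
$$a=\frac{\pi}{\pi_z}\,p\quad\text{if }\pi_z\ge\pi,\qquad a=p+\frac{\pi-\pi_z}{1-\pi_z}(1-p)\quad\text{if }\pi_z<\pi.$$
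Then $a$ is a positive contraction in the centralizer, and
$$a\le p+\pi,\qquad\varphi_z(a)=\pi,\qquad\varphi_z(a^2)\ge\pi-|\pi-\pi_z|.$$
In particular $\mathbb E\,\varphi(a\,\beta^ja)\le4\pi^2+\pi t_j$. By (7), the nonnegative quantity
$$\sum_{j\in J}\big(\varphi(a\,\beta^ja)/\pi\big)^{1/2}+\sum_{z\text{ good}}\varphi(z)|\pi_z-\pi|/\pi$$
has expectation $o(1)$. So we can choose $p$ with
$$\sum_{j\in J}\varphi(a\,\beta^ja)^{1/2}=o(\sqrt\pi),\qquad\|a\|^2\ge(1-2\delta-o(1))\pi. \tag{8}$$

**Step 3: measure and reset.** Write $a$ as a convex combination of projections in the centralizer of $\mathcal D$. This gives a projection $\hat p\in\mathcal D\otimes\mathbb C^k$, in the centralizer of $\hat N=N\otimes\mathbb C^k$, with $E_N\hat p=a$.

Let $Q=\mathcal D'\cap N$, and let $\mathcal E:\hat N\to Q$ be the expectation. Lemma 2.1(1) gives $\mathcal E(\hat p)=\pi$. Hence multiplication by $\hat p$, or by $\hat p^\perp=1-\hat p$, embeds $Q$ in the corresponding corner of $\hat N$ with its normalized state. The algebra $Q$ and these corners are generated by their local parts, so they are $\Gamma$-algebras.

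Give $N\oplus N$ the weights $1-\pi$ and $\pi$, and define $T:N\oplus N\to N$ by
$$T(x_0,x_1)=E_N\big[\hat p\,\mathcal E(x_1)+(1-\pi)\hat p^\perp x_0\hat p^\perp+\hat p^\perp\mathcal E(\hat px_0\hat p)\big].$$

This map is tame. Compressing $x_0$ to the two corners gives three summands $\hat N$, $\hat p^\perp\hat N\hat p^\perp$ and $\hat p\hat N\hat p$, with weights $\pi$, $(1-\pi)^2$ and $\pi(1-\pi)$. Send the first through $Q$ to $\hat p\hat N\hat p$. Send the second identically, and the third through $Q$, to $\hat p^\perp\hat N\hat p^\perp$. The mixing rule yields the bracket above.

We have $T(0,1)=a$. The map $\bar Tx=T(x,x)$ fixes $Q$ pointwise. For all $x\in N$,
$$\|\bar Tx-x\|\le2\sqrt\pi\|x\|+\|\hat px\|+2\|x\hat p\|. \tag{9}$$
For $x=\beta^ja$, both $\|\hat px\|^2$ and $\|x\hat p\|^2$ are at most $\varphi(a\,\beta^ja)$. Also $\|a\|\le\sqrt\pi$, and $\beta^ja\in Q$ for $j\notin J\cup\{0\}$. By (8) and (9),
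$$\sum_{j\ne0}\|\bar T\beta^ja-\beta^ja\|=o(\sqrt\pi). \tag{10}$$
For $y\in F$, all but $O(K)$ translates lie in $Q$. Since $y$ is a finite sum of eigenoperators, (9) is $O(\sqrt\pi)$ for each of the others. Thus
$$\sum_j\|\bar T\beta^jy-\beta^jy\|=O(K\sqrt\pi)=o(1). \tag{11}$$

**Step 4: equivariance.** Let $T_j$ be the translate of $T$ by $j$. Regard it as a map of $N\otimes L^\infty(\Omega_\pi)$ into itself that acts on $N$ and the coordinate $\omega_j$. Compose the $T_j$ for $j\in[-n,n]^d$, in any order, and then apply $E_N$. Call the result $\Lambda_n$.

For contractions, $\|S_1\cdots S_mx-x\|\le\sum_i\|S_ix-x\|$. So $\|\Lambda_n(y\otimes1)-y\|$ is bounded by (11) for every translate $y$ of an element of $F$.

For $i\in[-n,n]^d$, the element $1\otimes\omega_i$ is unchanged until $T_i$ sends it to $\beta^ia$. So $\|\Lambda_n(1\otimes\omega_i)-\beta^ia\|$ is bounded by (10).

Consider the tame maps satisfying these bounds for all translates and all $i$. They form a compact convex set, which contains the limit points of $(\Lambda_n)$ and is invariant under conjugation by translations. By the Markov–Kakutani theorem it contains an equivariant map $\Lambda$. Finally, (8) gives
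$$D_\Lambda(1\otimes\omega_0)^2=\pi-\|\Lambda(1\otimes\omega_0)\|^2\le(2\delta+o(1))\pi.$$
Take $K$ large. ∎

## 7. The isomorphism theorem

Let $\mathcal J(M,N)$ be the space of tame equivariant maps. It is compact and metrizable, and it contains the trivial map.

**Theorem 7.1.** *Under the standing assumptions of §5, the embeddings form a dense $G_\delta$ in $\mathcal J(M,N)$. If $q_M=q_N$ and $\Gamma(M)=\Gamma(N)$, so do the conjugacies.*

*Proof.* The sets $\{\Phi:D_\Phi(x)<\varepsilon\}$ are open, since the norm is weakly lower semicontinuous. It suffices to prove that they are dense for local $x$. Baire's theorem then gives the first statement. For the second, apply the first also to $\mathcal J(N,M)$ and take adjoints: if $\Phi$ and $\Phi^*$ are both isometric, they are mutually inverse.

Fix $\Phi\in\mathcal J(M,N)$, finite sets $X\subset M$ and $Y\subset N$ of local unit vectors, and $\varepsilon>0$. We construct $\Xi\in\mathcal J(M,N)$ such that $D_\Xi(x)$ and $|\langle y,(\Xi-\Phi)x\rangle|$ are $O(\sqrt\varepsilon)$ for $x\in X$ and $y\in Y$.

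**The block code.** Choose $\ell$ so that $\alpha^tX\subset A_\ell$ and $\beta^tY\subset B_\ell$ for all but a proportion $\varepsilon$ of $t\in[0,\ell)^d$. Take $L$ and $\Psi:\mathcal A\to\mathcal B$ from Proposition 5.2. Let $G\subset[0,L)^d$ consist of the $t$ whose residue modulo $\ell$ has this property. For $t\in G$ put $x^{(t)}=\beta^{-t}\Psi\alpha^tx$. Then
$$L^{-d}\sum_{t\in G}\|x^{(t)}\|^2\ge1-2\varepsilon,\qquad\Big|L^{-d}\sum_{t\in G}\langle y,x^{(t)}\rangle-\langle y,\Phi x\rangle\Big|\le2\varepsilon. \tag{12}$$

**The random tiling.** For $\omega\in\Omega_\pi$, call $v$ a marker if $\omega_v=1$. Assign each site to its nearest marker in Euclidean distance, breaking ties lexicographically. A cube $v+Lk+[0,L)^d$, with $k\in\mathbb Z^d$, is a *tile* if all its sites are assigned to the marker $v$. Tiles are disjoint and depend equivariantly on $\omega$.

For $t\in[0,L)^d$, let $f_t$ be the indicator that $-t+[0,L)^d$ is a tile. These events are disjoint and equally likely. If the origin lies in no tile, its distances to the two nearest markers differ by at most $2\sqrt dL$. The probability of this tends to $0$ as $\pi\to0$, because the markers, rescaled by $\pi^{1/d}$, converge to a Poisson process. Hence $\mathbb Ef_t\to L^{-d}$.

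For a finite set of tiles, take the expectation onto the join of the corresponding translates of $\mathcal A$. Follow it by the product of the translates of $\Psi$. Product maps are consistent contractions. So, by martingale convergence, these maps converge strongly as the set increases to all tiles. Call the limit $\Psi_\omega$.

The map $\tilde\Psi:M\to N\otimes L^\infty(\Omega_\pi)$ given by $(\tilde\Psi x)(\omega)=\Psi_\omega x$ is equivariant. It is also tame. Indeed, using only the tiles inside $[-n,n]^d$ gives finitely many cases, hence a tame map by the mixing rule, and these maps converge to $\tilde\Psi$.

On the event $f_t=1$, with $t\in G$, we have $\Psi_\omega x=x^{(t)}$. Put $\tilde x=\sum_{t\in G}x^{(t)}\otimes f_t$. For small $\pi$, (12) gives $\|\tilde x\|^2\ge1-3\varepsilon$. Since $\tilde x$ is an orthogonal projection of $\tilde\Psi x$,
$$D_{\tilde\Psi}(x)^2\le3\varepsilon,\qquad\|\tilde\Psi x-\tilde x\|^2\le3\varepsilon. \tag{13}$$

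**Removing the randomness.** Take $\pi$ and $\Lambda$ from Proposition 6.1, with $F$ containing $Y$ and all the $x^{(t)}$. Let $\eta\to0$, with $L$ fixed. We claim that $D_\Lambda(1\otimes f_t)\to0$.

The map $\Lambda$ sends $L^\infty(\Omega_\pi)$ into the centralizer. So $\langle\Lambda f,\Lambda g\rangle$ defines a symmetric self-coupling $(\omega,\omega')$ of $\Omega_\pi$. For an indicator $g$ depending on $n$ coordinates,
$$D_\Lambda(g)^2=\tfrac12\mathbb P\big(g(\omega)\ne g(\omega')\big)\le n\,D_\Lambda(\omega_0)^2\le n\eta\pi.$$
Let $g$ be $f_t$ times the indicator that some marker lies within distance $R\pi^{-1/d}$ of the origin. For small $\pi$, this function depends on $O(R^d/\pi)$ coordinates, and $\|f_t-g\|^2\le e^{-cR^d}$ with $c=c(d)>0$. Letting $\eta\to0$ and then $R\to\infty$ proves the claim.

By (3), $D_\Lambda(\tilde x)\to0$. By (2), $\|\Lambda^*y-y\otimes1\|\to0$. Put $\Xi=\Lambda\tilde\Psi$. From (1), (12) and (13),
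$$D_\Xi(x)\le2\sqrt{3\varepsilon}+o(1),\qquad|\langle y,(\Xi-\Phi)x\rangle|\le\sqrt{3\varepsilon}+2\varepsilon+o(1).\qquad∎$$

## 8. Independence of the net

We use the following form of Marton's sequential coupling [Ma]. Let $Y$ be $Y^\ell$ restricted to $[0,m)^d$, and let $Z$ be the random fibre of $A_{m\ell}$.

**Coupling principle.** Suppose $(Y,Z)$ is coupled with independent random words $X_1,\dots,X_n$ that occupy disjoint blocks of equal size. Assume that:

- the blocks cover a proportion $1-o(1)$ of the sites;
- $X$ differs from $Y$ on an expected proportion at most $\varepsilon$ of the covered sites;
- on average over $i$, the law of $(X_i,(Z,X_{<i}))$ is within $o(1)$, in total variation, of the product of its two marginals.

Then $\sum_z\varphi(z)\bar d(\mu_z,\mu)\le2\varepsilon+o(1)$.

To see this, couple the law of $X$ given $Z=z$ to the law of $X$, one block at a time and optimally at each step. The expected proportion of differing blocks is $o(1)$. Now use the triangle inequality for $\bar d$.

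**Proposition 8.1.** *A net is VWB if each $Y^\ell$ is a factor of an i.i.d. process and the Shannon entropy $H(Y^L_0)$ is $o(L^d)$.*

*Proof.* Approximate the factor map by one of finite range. Apply it inside large disjoint blocks, with a fixed letter near their boundaries. This gives independent words $X_i$ as above. Adjoin $Z$ conditionally independently given $Y$. Then
$$\sum_iI(X_i;Z,X_{<i})=I(X;Z)\le H(Z)=o(n).$$
Pinsker's inequality gives the last hypothesis of the coupling principle. ∎

Let $P=(P_e)$ be a finite partition of unity by projections in the centralizer, whose $\ell\mathbb Z^d$-translates commute. It defines a classical process. Let $h(M)$ be the supremum, over all such $\ell$ and $P$, of $\ell^{-d}$ times the entropy rate of this process.

Clearly $h$ is increasing under equivariant embeddings. Taking for $P$ minimal projections of $A_\ell$, Lemma 2.1 shows that $h(M)\ge q$ for every net.

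**Proposition 8.2.** *If $M$ has a VWB net $(B_I)$, then its entropy $q$ equals $h(M)$, and every other net $(A_I)$ is VWB.*

*Proof.* Take $\ell$ and $P$ as above, with process $Y$, and let $\varepsilon>0$. Approximate the $P_e$ by $B$-local elements, and apply Lemma 5.1(2) with a large multiple of $\ell$ in place of $\ell$. This gives a multiple $k$ of $\ell$ and a fibrewise map $\kappa:B_k\to C$ such that, with $V=\kappa E_{B_k}$,
$$S(C)\le(1+\varepsilon)q(B_k),\qquad\operatorname{Av}_j\sum_eD_V(\alpha^{\ell j}P_e)^2\le\varepsilon .$$

For a word $u$ on $[0,k/\ell)^d$, let $P_u$ be its projection, and put $F_u=V^*VP_u\in B_k$. The $F_u$ are positive elements of the centralizer with sum $1$. Since $\kappa$ is fibrewise, $F_u$ has the same expectation in every fibre of $B_k$. Thus
$$E_{B_k'\cap M}(F_u)=\varphi(F_u)1. \tag{14}$$

Take $n$ of the $k$-blocks. Let $(R_b)$ be any finite partition in the centralizer that refines the partition given by $Y$ on those blocks. The formula
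$$\mathbb P(b,(u_i))=\varphi\Big(R_b\prod_i\alpha^{ki}(F_{u_i})\Big)$$
couples this partition with random words $X_i=u_i$. They are independent by (14). The expected proportion of sites where $X\ne Y$ is
$$1-\operatorname{Av}_j\sum_e\|V\alpha^{\ell j}P_e\|^2\le\varepsilon.$$

*Entropy.* Given $b$, the variable $X$ is the outcome of the measurement $(\bigotimes_iVP_{u_i})$ on $C^{\otimes n}$ in the state
$$\bigotimes_ic_i\mapsto\varphi\Big(R_b\prod_i\alpha^{ki}\kappa^*c_i\Big)\Big/\varphi(R_b).$$
These states average to the product state. Holevo's bound [Ho] says that the mutual information is at most the entropy of the average state. So $I(X;Y)\le nS(C)$. Fano's inequality now bounds the entropy rate of $Y$ by
$$(1+\varepsilon)\ell^dq+H(\varepsilon,1-\varepsilon)+\varepsilon\log|P|.$$
Hence $h(M)\le q$.

*VWB.* Let $P$ consist of the minimal central projections of $A_\ell$. Let $(R_b)$ be the joint partition of $Y$ and the random fibre $Z$ of $A_L$. Use the $k$-blocks at distance at least $\sqrt L$ from the complement of $[0,L)^d$.

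By the coupling principle, it suffices to show that $X_i$ becomes independent of $(Z,(X_{i'})_{i'\ne i})$ in total variation, uniformly in $i$, as $L\to\infty$.

Choose any $i=i(L)$ and translate that block to the origin. The translated cubes $I_L$ eventually contain every finite set. Let $g_L(z,u')\in[-1,1]$ be any function of $Z$ and the other words. Write $F_{u'}$ for the product of the effects of those words, and define an operator on $L^2(M)$ by
$$W_L\xi=\sum_{z,u'}g_L(z,u')\,z\,\xi\,F_{u'}.$$
The operators $\xi\mapsto z\xi F_{u'}$ are positive and sum to $1$, so $W_L$ is a self-adjoint contraction. It commutes with left multiplication by $A_{I_L}$ and with right multiplication by $B_k$.

Any weak limit point $W$ therefore commutes with $M$ and with right multiplication by $B_k$. So $W=J_\varphi cJ_\varphi$ for some $c\in B_k'\cap M$, where $J_\varphi$ is the modular conjugation. In particular $W1\in L^2(B_k'\cap M)$. By (14), $W1$ is orthogonal to $F_u-\varphi(F_u)$. Consequently
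$$\operatorname{Cov}\big(g_L,1_{\{X_i=u\}}\big)=\langle W_L1,F_u-\varphi(F_u)\rangle\to0 .$$
The choices of $g_L$ and $i(L)$ were arbitrary, and there are finitely many $u$. This proves the required independence. ∎

## 9. Proofs of the main statements

**The Bernoulli models.** For $\mathcal B(\rho,G)$ use the net $A_I=(M_n^{\otimes I})^G$. Its centre processes are i.i.d. By Schur–Weyl duality, the irreducible representations of $U(n)$ occurring in $(\mathbb C^n)^{\otimes I}$ are polynomially bounded in number and dimension. By restriction, the same holds for $G$. Hence
$$H(Y^L_0)=O(\log L),\qquad q(A_L)=L^dS(\rho)-O(\log L).$$
By Proposition 8.1 the net is VWB, with entropy $S(\rho)$.

For a countable tensor product, use the first $k(|I|)$ factors in $A_I$, where $k$ increases to infinity slowly enough that $H(Y_0^L)=o(L^d)$. This net is VWB, and its entropy is the sum of the entropies.

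Given $(h,\Gamma)$, write $h=\sum h_k$ with $0<h_k<\infty$, and let $(\gamma_k)$ generate $\Gamma$. By continuity there is a faithful density $\rho_k$, of large enough size, that has entropy $h_k$ and two eigenvalues in the ratio $\gamma_k$. Let $G_k$ consist of the unitaries $\chi(\rho_k)$, where $\chi$ runs over the characters of the discrete group $\mathbb R_+^*$ with $\chi(\gamma_k)=1$. Then $\Gamma(\mathcal B(\rho_k,G_k))=\gamma_k^{\mathbb Z}$. So the tensor product has invariants $(h,\Gamma)$.

**Theorem A.** By Theorem 7.1, a system with a VWB net is conjugate to the model with the same invariants. The converse, and the independence of the net, follow from Proposition 8.2. ∎

**Theorem B and Corollary C.** Sufficiency is Theorem 7.1. Necessity holds because $h$ and $\Gamma$ are increasing under equivariant embeddings. The models were constructed above. ∎

**Corollary D.** The trace is multiplicative over disjoint intervals, so the centre processes are i.i.d. We have $H(Y_0^L)=H_L$ and
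$$q(A_L)=\sum_Up_L(U)\log m_U=L\log\dim X-H_L-\sum_Up_L(U)\log\dim U. \tag{15}$$
If $H_L=o(L)$, Proposition 8.1 and Theorem A show that the system is Bernoulli.

Conversely, minimal projections of $A_L$ generate an i.i.d. process of entropy $q(A_L)+H_L$. If the system is Bernoulli, Proposition 8.2 gives $q(A_L)+H_L\le Lq$. Since $q\le\log\dim X<\infty$, it follows that $H_L=o(L)$.

For a finite depth subfactor $\mathcal N\subset\mathcal M$, take the $\mathcal N$-bimodule $X=L^2(\mathcal M)$, whose dimension is the index $\lambda$. Only finitely many $U$ occur, so (15) gives $h=\log\lambda$.

For the Jones projections, take the generator of the Temperley–Lieb–Jones category, of dimension $\sqrt\lambda\le2$. The number of simple objects occurring in $X^{\otimes L}$ and their dimensions are at most $L+1$. So $h=\frac12\log\lambda$.

In both cases $\Gamma=\{1\}$, and Theorem B applies. ∎

**Corollary E.** Kümmerer and Maassen [KM] proved that an asymptotically complete chain is conjugate to the shift on $C^{\otimes\mathbb Z}$. The classification then follows from Corollary C.

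Conversely, suppose $T$ is Bernoulli, so that it has a net. The expectations onto the local algebras approximate any eigenoperator by local ones with the same eigenvalue and no larger operator norm. Locality therefore gives $\|[T^na,b]\|\to0$ for all $a,b\in A$. For matrix units $e_{ik}$ of $A$ that diagonalize its density,
$$x-Qx=\sum_{i,k}\varphi(e_{ii})\,[x,e_{ki}]\,e_{ik}.$$
Taking $x=T^na$ proves asymptotic completeness. ∎

**An example with correlations.** Let $\mu$ be a translation-invariant Gibbs measure for a real-valued finite-range interaction on $\{1,\dots,n\}^{\mathbb Z^d}$, $n\ge2$. Suppose $\mu$ is a factor of an i.i.d. process. Composing it with the diagonal expectation gives a KMS state of the quantum spin system.

Let $A_I$ be the full matrix algebra on the interior of $I$, tensored with the diagonal algebra on a boundary layer wider than the range of the interaction. This is a net whose centres record only boundary configurations. By Proposition 8.1 and Theorem A, the quantum system is Bernoulli.
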